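# The isoperimetric problem in the complex, quaternionic and octonionic projective planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isoperimetric regions of $\mathbb CP^2$, $\mathbb HP^2$ and $\mathbb OP^2$ are geodesic balls and their complements, for every volume. The main step is a classification of volume-preserving stable hypersurfaces of small mean curvature.

## 1. Introduction

Koike [Ko] asks when the volume-preserving mean curvature flow in a symmetric space converges to a tube of constant radius. The flow decreases area at fixed volume, so the underlying problem is to identify its stable equilibria and its minimizers. In projective spaces there is a long-standing conjecture, due to Berger [Be] and recorded by Ros [Ro]: isoperimetric regions are tubes around projective subspaces.

The previously known results are as follows.

- Ritoré and Ros [RR] treated $\mathbb RP^3$, and Viana [Vi] treated $\mathbb RP^n$. The real case transfers through the Hopf fibrations only at volumes where the real minimizer is Hopf invariant. For $\mathbb CP^2$ and $\mathbb HP^2$ this fails at half volume.
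- In the other projective spaces, balls are isoperimetric for sufficiently small volumes [Na].
- Barbosa, do Carmo and Eschenburg [BCE] determined which tubes are stable. Battaglia, Monti and Righini [BMR] characterized spheres among stable hypersurfaces of $\mathbb CP^n$ under an additional curvature hypothesis.
- Kalaj [Ka] recently proved that balls are isoperimetric in the rank one symmetric spaces of *noncompact* type.

We prove the conjecture for all three non-real projective planes. Throughout, $M=\mathbb KP^2$ with $d=\dim_{\mathbb R}\mathbb K\in\{2,4,8\}$, and the sectional curvatures of $M$ range over $[1,4]$.

**Theorem 1.** *Let $\Omega\subset M$ have finite perimeter and $0<|\Omega|\le |M|/2$. Let $\Omega^*$ be a geodesic ball of the same volume. Then*
$$\operatorname{Per}(\Omega)\ge \operatorname{Per}(\Omega^*).$$
*Equality holds only if, up to a null set, $\Omega$ is a geodesic ball, or $|\Omega|=|M|/2$ and $\Omega$ is the complement of one.*

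For larger volumes the minimizers are therefore complements of balls, that is, tubes around projective lines. In $\mathbb CP^2$ the inequality reads
$$\operatorname{Per}(\Omega)\ge 2\pi^2v^{3/4}(1-\sqrt v)^{1/2},\qquad v=|\Omega|/|M|\le\tfrac12 .$$
By the usual radial rearrangement, Theorem 1 also gives the sharp Faber–Krahn inequality for domains of at most half the volume.

The mean curvature $H$ is the trace of the shape operator, and *stable* means stable under volume-preserving variations. Put
$$H_2=1/\sqrt7,\qquad H_4=0.302,\qquad H_8=0.275 .$$

**Theorem 2.** *Let $\Sigma$ be a closed, two-sided, immersed, stable hypersurface of constant mean curvature in $M$, or the regular part of an isoperimetric boundary. If $|H|\le H_d$, then $\Sigma$ lies in a geodesic sphere.*

We do not treat $\mathbb KP^n$ for $n\ge3$.

**Outline.** A divergence identity gives a sharp lower bound for the Jacobi potential. For $d=2$ it is a form of Yano's formula, a classical tool for real hypersurfaces. Combined with the method of Bavard and Pansu [BP], it reduces Theorem 1 to half volume. There the model profile has a corner, and we need Theorem 2.

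To prove Theorem 2, we embed $M$ in the Hermitian matrices and simultaneously diagonalize the mean position and the mean normal of $\Sigma$. Each eigenvector gives test functions related to those of [CRR] and [Vi], and these yield a sharp bound on the eigenvalue. Two of the three eigenvalues have the same sign, which forces equality.

All decimals below are exact rational numbers.

## 2. Preliminaries

Set
$$\ell=d-1,\qquad m=3d-2,\qquad B=\ell(2d-1)/d .$$
The manifold $M$ is Einstein, with constant $5d-4$.

### The matrix model

We use the following standard facts; see [Bs, Ch. 3] and [FK].

Let $\mathcal J$ be the Hermitian $3\times3$ matrices over $\mathbb K$, with $a\circ b=(ab+ba)/2$ and $\langle a,b\rangle=\operatorname{tr}(a\circ b)$. The trilinear form $\langle a\circ b,c\rangle$ is symmetric. The plane $M$ is the set of idempotents of trace one, with metric $v\cdot w=\frac12\langle v,w\rangle$. For $e\in M$, multiplication by $e$ has eigenvalues $0,\frac12,1$.

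For a unit vector $v\in T_XM$, put $Y_v=v^2-X\in M$. Then $X\circ Y_v=0$ and $X\circ v=Y_v\circ v=v/2$. The geodesic with initial velocity $v$ is
$$\cos^2\! r\,X+\sin r\cos r\,v+\sin^2\! r\,Y_v .$$
Let $[v]\subset T_XM$ be the $\mathbb K$-line through $v$. The point $Y_v$ depends only on $[v]$, and $w\mapsto2Y_v\circ w$ is the orthogonal projection $\pi_{[v]}$.

We may identify $T_XM$ with $\mathbb K^2$ so that a given unit vector is $(1,0)$ and the $\mathbb K$-lines are $\{(u,cu):u\in\mathbb K\}$ and $0\oplus\mathbb K$. Parallel transport preserves $\mathbb K$-lines. The Jacobi operator $R(\cdot,v)v$ equals $4$ on $[v]\cap v^\perp$ and $1$ on $[v]^\perp$.

For $e\in M$, the function $x=\langle X,e\rangle=\cos^2\operatorname{dist}(X,e)$ satisfies
$$\begin{gathered}
\bar\nabla^2x(v,v)=2(\langle Y_v,e\rangle-x),\qquad \bar\Delta x=2d(1-3x),\\
|\bar\nabla x|^2=4x(1-x),\qquad |\pi_{[v]}\bar\nabla x|^2=4x\langle Y_v,e\rangle .
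\end{gathered}\tag{1}$$

### Hypersurfaces

Let $\Sigma$ be as in Theorem 2, for now with no restriction on $H$. Let $\nu$ be a unit normal and $A=\bar\nabla\nu$. Put
$$q=|A|^2+5d-4,\qquad L=\Delta+q,$$
and let $\mathbb E$ denote the average over $\Sigma$. Stability means that
$$\mathbb E[qf^2]\le \mathbb E|\nabla f|^2\quad\text{whenever }\mathbb Ef=0 .$$

Isoperimetric regions exist for every volume. Their boundaries are smooth, stable and of constant mean curvature outside a closed set of dimension at most $2d-8$ [Mo]. By [MR] there are cutoffs $\chi_j\in C_c^\infty(\Sigma)$ with $0\le\chi_j\le1$, $\chi_j\to1$ almost everywhere and $\int|\nabla\chi_j|^2\to0$.

Apply stability to $\chi_j$ minus a suitable multiple of a fixed bump function. This gives $|A|\in L^2$. The cutoffs then extend stability to bounded smooth $f$ with $\nabla f\in L^2$, and the divergence theorem to smooth $L^2$ fields with integrable divergence. This justifies every integration below. Locally constant test functions show that $\Sigma$ is connected.

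Write $T\Sigma=\mathcal V\oplus\mathcal D$, where $\mathcal V=[\nu]\cap\nu^\perp$ has rank $\ell$ and $\mathcal D=[\nu]^\perp$ has rank $d$. For an orthonormal frame $\xi_i$ of $\mathcal V$, define
$$a=\frac1\ell\sum_i A\xi_i\cdot\xi_i,\qquad z=\frac1\ell\sum_i(\nabla_{\xi_i}\xi_i)^{\mathcal D}.$$

We regard the position $X$, the normal $K=\nu$ and $Y=Y_\nu$ as $\mathcal J$-valued functions on $\Sigma$, with averages $\bar X,\bar K,\bar Y$. Given $e\in M$, put
$$x=\langle X,e\rangle,\quad y=\langle Y,e\rangle,\quad k=\langle K,e\rangle=\partial_\nu x,\quad \zeta=-\tfrac12 z\cdot\nabla x .$$
By (1),
$$\sigma:=|(\nabla x)^{\mathcal V}|^2=4xy-k^2\ge0,\qquad \zeta^2\le|z|^2x(1-x-y),\tag{2}$$
$$|\nabla x|^2=4x(1-x)-k^2,\qquad \tfrac12\Delta x=d-(3d-1)x-y-\tfrac12Hk .\tag{3}$$

Finally, define $t>0$, $\mu$ and $a_t$ by
$$H=\frac\ell t-(2d-1)t,\qquad \mu=\frac\ell t+(2d-1)t>|H|,\qquad a_t=\frac1t-t .$$
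A geodesic sphere of radius $R$ with *inward* normal has $t=\cot R$, and its shape operator is $a_t$ on $\mathcal V$ and $-t$ on $\mathcal D$. Set
$$\Psi(a)=Ba^2-\frac mdHa+\frac{H^2}d-d=\mu(a-a_t)+B(a-a_t)^2 .\tag{4}$$

## 3. Pointwise formulas

**Lemma 3.** *For $0<s\le1$,*
$$q+(1-s)\operatorname{div}z\ \ge\ 2m+Ha+s\Psi(a)+(1+s)|z|^2 .\tag{5}$$
*If equality holds and $z=0$, then $A$ preserves $\mathcal V$ and $\mathcal D$ and is scalar on each. Moreover,*
$$\operatorname{div}(\nabla x)^{\mathcal V}=-2\ell\,(x-y+\tfrac12ak+\zeta),\tag{6}$$
$$\begin{aligned}X\circ LK&=-2HX+2\ell K,\\ K\circ LK&=2\ell(aK-z)+4\ell(X+Y)-2HK .\end{aligned}\tag{7}$$

*Proof.* Use coordinates with $\nu=(1,0)$, so that $\mathcal V=\operatorname{Im}\mathbb K\oplus0$ and $\mathcal D=0\oplus\mathbb K$. Let $J_i$ be right multiplication by $\xi_i$ on $\mathcal D$. The $J_i$ are skew and orthogonal, and they anticommute.

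Along a curve with velocity $v$, in a parallel frame, the slope $c$ of the line $[\nu]$ has derivative $(Av)^{\mathcal D}$. Hence
$$(\nabla_v\xi_i)^{\mathcal D}=J_i(Av)^{\mathcal D}.$$
Put $w_i=(A\xi_i)^{\mathcal D}$. Let $\beta$ be the $\mathcal D$-block of $A$, and let $b=\operatorname{tr}\beta=H-\ell a$. Then $\ell z=\sum J_iw_i$, so
$$|w|^2:=\sum|w_i|^2\ge\ell|z|^2 .$$
The mean curvature vector of the distribution $\mathcal D$ in $\Sigma$ vanishes, because $\operatorname{tr}(J_i\beta)=0$. Therefore
$$\operatorname{div}(\nabla x)^{\mathcal V}=\sum_i\nabla^2x(\xi_i,\xi_i)+\ell z\cdot\nabla x,$$
and (6) follows from (1).

Let $v_\alpha$ be an orthonormal frame of $\mathcal D$. Since $\mathcal D$ has zero mean curvature, Walczak's formula for orthogonal complementary distributions [Wa] reads
$$\begin{aligned}\ell\operatorname{div}z={}&\sum\sec_\Sigma(\xi_i,v_\alpha)+\sum(\nabla_{\xi_i}\xi_j)^{\mathcal D}\cdot(\nabla_{\xi_j}\xi_i)^{\mathcal D}\\&+\sum(\nabla_{v_\alpha}v_\gamma)^{\mathcal V}\cdot(\nabla_{v_\gamma}v_\alpha)^{\mathcal V}-\ell^2|z|^2 .\end{aligned}$$
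The three sums are evaluated as follows.

- By the Gauss equation, the first is $d\ell+\ell ab-|w|^2$.
- The second is $2|w|^2-\ell^2|z|^2$, since $J_jw_i\cdot J_iw_j=-J_iw_i\cdot J_jw_j$ for $i\ne j$.
- The third is $\sum_i\operatorname{tr}(J_i\beta J_i\beta)\ge-\ell|\beta|^2$.

Thus
$$\operatorname{div}z\ge d+ab-|\beta|^2-(2\ell-1)|z|^2 .$$
Add $1-s$ times this inequality to $|A|^2\ge\ell a^2+2\ell|z|^2+|\beta|^2$, and use $|\beta|^2\ge b^2/d$. Since $\Psi(a)=b^2/d-ab-d$, we obtain (5) and its equality statement.

For (7), differentiate $k=\bar\nabla x\cdot\nu$ twice. The Codazzi equation gives $\operatorname{div}A=0$, so
$$\Delta k=2\langle A,\bar\nabla^2x\rangle-H\bar\nabla^2x(\nu,\nu)-|A|^2k+(\overline{\operatorname{div}}\,\bar\nabla^2x)(\nu)-\bar\nabla^3x(\nu,\nu,\nu).$$
The last two terms add up to $(-6d+5d-4)k+4k=-dk$. Let $\kappa_j$ be the principal curvatures and $u_j$ the principal directions. Then
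$$LK=4\sum_j\kappa_jY_{u_j}-2H(X+Y)+4\ell K .$$
For a unit vector $u=(\xi,v)$ with $\xi$ imaginary, $\pi_{[u]}\nu=(|\xi|^2,-v\xi)$. Hence
$$2K\circ\sum_j\kappa_jY_{u_j}=\sum_j\kappa_j\pi_{[u_j]}\nu=\ell(aK-z).$$
Together with $X\circ Y_{u_j}=0$, this proves (7). ∎

## 4. Two consequences of stability

For $e\in M$ define
$$p=\mathbb Ex,\qquad \tau=-\frac{\mathbb Ek}{2p},\qquad \rho=\frac{\mathbb Ey}p,\qquad \eta=\rho-\tau^2 .$$
Here $p>0$, because $\{x=0\}$ has codimension $d\ge2$ in $M$. By (2) and (3),
$$\eta\ge0,\qquad d/p=3d-1+\rho-H\tau .\tag{8}$$

For $0<s\le1$, abbreviate
$$h=(1-sm/d)H,\qquad c_s=s(d-H^2/d).$$
Multiply (5) by a function $\varphi(x)\ge0$, multiply (6) by a function $g(x)$, and integrate by parts. The result is
$$\begin{aligned}\mathbb E[(q-2m)\varphi]\ge\mathbb E\Big[&\varphi\big(sBa^2+ha-c_s+(1+s)|z|^2\big)+\big(g-2(1-s)\varphi'\big)\zeta\\&+g\,(x-y+\tfrac12ak)-\frac{g'\sigma}{2\ell}\Big].\end{aligned}\tag{9}$$

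### The matrix test

Call $e$ an *eigenpoint* if $e\circ(\bar K+2\tau\bar X)=0$.

**Lemma 4.** *Let $e$ be an eigenpoint. If $\tau=0$, then $\rho=0$. If $\tau>0$, then for all $s\in(0,1]$ and $g\in\mathbb R$,*
$$\begin{aligned}H\Big(\frac1\tau-\tau\Big)-\frac{2\ell\eta}{\tau^2}\ \ge{}& g(1-\rho)-c_s-\frac{(h-g\tau)^2+g^2\eta}{4sB}\\&-\frac{(g-2+2s)^2(2d-1-\ell\rho-H\tau)}{4d(1+s)} .\end{aligned}\tag{10}$$

*Proof.* Let $T=K+2\tau X$. The components of $T$ in the eigenspaces of $e\circ$ with positive eigenvalue have mean zero. Stability therefore gives $\mathbb E\langle e\circ T,LT\rangle\le0$. From (3), (7) and the integral of (6),
$$\begin{aligned}
\mathbb E\langle e\circ X,LX\rangle&=\mathbb E[(q-2m)x]+p(2\ell+H\tau),\\
\mathbb E\langle e\circ K,LX\rangle=\mathbb E\langle e\circ X,LK\rangle&=-p(2H+4\ell\tau),\\
\mathbb E\langle e\circ K,LK\rangle&=p(8\ell\rho+4H\tau).
\end{aligned}$$
If $\tau=0$, this gives $\rho=0$. If $\tau>0$, it shows that $\mathbb E[(q-2m)x]/p$ is at most the left side of (10).

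Now take $\varphi=x$ and $g$ constant in (9). By (2),
$$sBxa^2+a(hx+\tfrac12gk)\ge-\frac{h^2x+hgk+g^2y}{4sB},$$
$$(1+s)x|z|^2+(g-2+2s)\zeta\ge-\frac{(g-2+2s)^2(1-x-y)}{4(1+s)} .$$
By (8), $\mathbb E[1-x-y]=p(2d-1-\ell\rho-H\tau)/d$. This proves (10). ∎

### The scalar test

Put
$$f=x-p,\qquad V=\mathbb Ef^2,\qquad W=\mathbb E[x(1-x)]=p(1-p)-V .$$
Multiplying (3) by $f$ and integrating gives
$$\mathbb E|\nabla f|^2=(6d-2)V+\mathbb E[2fy+Hfk].$$
Since also $\mathbb E|\nabla f|^2=4W-\mathbb Ek^2$ and $k^2\le4xy$, we have
$$(6d+2)V\ge4p(1-p)-\mathbb E[2fy+Hfk+4xy].\tag{11}$$

Stability gives $\mathbb E[(q-2m)f^2]\le2V+\mathbb E[2fy+Hfk]$. Apply (9) with $\varphi=f^2$ and $g=\lambda f$, and complete the squares in $af$ and $|z||f|$. If $\lambda\ell\ge8sB$, the coefficient of $\sigma$ is at most that of $k^2$. Using $k^2+\sigma=4xy$, we then obtain
$$\begin{aligned}0\le{}&\Big(2-\lambda+c_s+\frac{h^2}{4sB}\Big)V+\frac{(\lambda-4+4s)^2}{4(1+s)}W\\&+\mathbb E\Big[(2+\lambda)fy+\Big(H+\frac{h\lambda}{4sB}\Big)fk+\frac{\lambda^2}{4sB}xy\Big].\end{aligned}\tag{12}$$

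By (2), $y+\theta k+\theta^2x\ge0$ for every real $\theta$. Taking $\theta=b/c$ and multiplying by $c(1-x)$ gives
$$\mathbb E[cxy+bxk]\le cp\rho-2bp\tau+\frac{b^2}cW\qquad(c>0,\ b\in\mathbb R).\tag{13}$$

## 5. The eigenvalue estimate

**Proposition 5.** *Suppose $|H|\le H_d$, and let $e$ be an eigenpoint with $\tau\ge0$. Then $\tau\ge t$. If $d=2$ and $H>0$, then also*
$$Ht\,\eta\le(\tau-t)\big(1/t+5t-Ht\tau\big).\tag{14}$$

We first exclude small values of $\tau$ when $H\ge0$.

**Lemma 6.** *If $0\le H\le H_d$, no eigenpoint has $0\le\tau\le0.23$.*

*Proof for $d=2$.* Here $H^2\le1/7$, so $H<0.378$. Take $g=3$ and $s=1/20$ in (10). For $\tau>0$ this gives
$$\frac H\tau-H\tau+2-\frac{2\rho}{\tau^2}\ge2.9-2.675H^2+18H\tau-33\rho-\frac{121}{840}(3-\rho-H\tau).$$
Consequently
$$(2-32.86\tau^2)\rho\le H\tau(1-19.14\tau^2)-0.085\tau^2 .\tag{15}$$
By Lemma 4, (15) also holds when $\tau=0$.

Suppose $0.17\le\tau\le0.23$. Since $\rho\ge\tau^2$, (15) implies
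$$2.085-32.86\tau^2-H(1/\tau-19.14\tau)\le0 .$$
The left side is concave in $\tau$ and affine in $H$. It exceeds $0.14$ at the four corners of $[0.17,0.23]\times[0,0.378]$, a contradiction.

Thus $\tau\le0.17$. Now (15) gives $\rho\le H\tau$, while $\rho-H\tau\ge-H^2/4$. By (8),
$$0.4\le p\le0.403 .$$

Take $s=1/5$ and $\lambda=18/5$ in (12):
$$0\le-1.171V+W/30+\mathbb E[5.6fy+2.8Hfk+10.8xy].$$
Add $0.09$ times (11) and substitute $V=p(1-p)-W$:
$$0\le-0.271p(1-p)-0.0556W+\mathbb E[(16.94x-5.78p)y+2.89Hfk].\tag{16}$$

Multiplying (3) by $x^2$ and integrating gives
$$18\,\mathbb Ex^3=12\,\mathbb Ex^2-\mathbb E[2x^2y+Hx^2k+2xk^2]\le12\,\mathbb Ex^2+\tfrac18H^2\,\mathbb Ex^3 .$$
Hence $\mathbb Ex^3/16\le0.042\,\mathbb Ex^2=0.042(p-W)$. Since $y+xk/4+x^3/16\ge0$, it follows that
$$0\le\mathbb E[y+xk/4]+0.042(p-W).$$

Add this to (16), and apply (13) with $c=16.94$ and $b=2.89H+1/4$, so that $b^2/c\le0.1064$. The total coefficient of $W$ is at most $0.0088$, and $W\le p(1-p)$. Dividing by $p$ gives
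$$(17.94-5.78p)\rho\ge0.262(1-p)-0.042+\big(5.78(1-p)H+0.5\big)\tau .$$
By the bounds on $p$,
$$\rho\ge0.0073+(0.22H+0.0319)\tau .\tag{17}$$

Insert (17) into (15) and move all terms to the left. The resulting expression is nonpositive. Its derivative in $H$ is $-\tau(0.56-11.9108\tau^2)\le0$, so it remains nonpositive at $H=0.378$. This gives
$$0\ge0.0146-0.148\tau-0.155\tau^2+3.45\tau^3 .$$
But the right side is at least
$$(\tau-0.135)^2(3.45\tau+0.7765)+0.0004-0.0013\tau,$$
which is positive on $[0,0.17]$. This is a contradiction.

*Proof for $d=4,8$.* Put $\tau_4=0.135$ and $\tau_8=0.12$. For $\tau>0$, take $g=3$ and $s=1/(10d)$ in (10). Then $4sB>1/2$, $c_s\le0.1$ and $0.9H\le h\le H$. The last fraction in (10) is at most $1/2$. Therefore
$$\Big(\frac{2\ell}{\tau^2}-21\Big)\eta\le\frac H\tau-2.4+3\tau^2+2(3\tau-h)^2 .\tag{18}$$
The left side is nonnegative.

If $\tau_d\le\tau\le0.23$, the right side does not decrease when $h$ is replaced by $0.9H$. It is then convex in each of $\tau$ and $H$, and negative at the four corners of $[\tau_d,0.23]\times[0,H_d]$. Hence $\tau\le\tau_d$.

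It follows that $|3\tau-h|\le0.405$, and (18) gives $0\le5\eta\le\tau(H-2\tau)$. Thus
$$H\ge2\tau,\qquad \rho\le\frac{3\tau^2+H\tau}5\le\min\Big\{0.02,\ \frac{H\tau}2\Big\}.\tag{19}$$
These inequalities also hold when $\tau=0$.

By (8), $3d-1-H^2/4\le d/p\le3d-1$. Combining (11), (13) with $c=6$ and $b=H$, and (19), we get
$$(6d+2)V/p\ge3.98(1-p)-0.056 .$$
This gives the following bounds.

| $d$ | $1-p$ | $V/p$ | $W/p$ |
|---|---|---|---|
| $4$ | in $[0.635,\,0.637]$ | $\ge0.095$ | $\le0.542$ |
| $8$ | in $[0.651,\,0.653]$ | $\ge0.0506$ | $\le0.603$ |

Use (12) with $\lambda=4-4s$, taking $s=1/10$ for $d=4$ and $s=1/16$ for $d=8$. This gives, respectively,
$$\begin{aligned}1.17V&\le\mathbb E\big[5.6fy+\tfrac{16}7Hfk+6.18xy\big],\\ 1.23V&\le\mathbb E\big[5.75fy+\tfrac{109}{56}Hfk+4.29xy\big].\end{aligned}$$
By (13) and the table, these imply
$$9.75\rho\ge0.089+2.9H\tau\quad(d=4),\qquad 8.05\rho\ge0.045+2.53H\tau\quad(d=8).$$
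With (19) we obtain $3.95\tau^2\ge0.089$ for $d=4$, and $2.99\tau^2\ge0.045$ for $d=8$. Both contradict $\tau\le\tau_d$. ∎

*Proof of Proposition 5.* Reversing $\nu$ changes the signs of both $H$ and $\tau$. So Lemma 6 excludes $\tau=0$ for either sign of $H$. It also shows that $\tau>0.23$ when $H>0$. In all cases $2\tau>H$, and we may choose
$$s=\frac{2\tau-H}{2\tau+\mu}\in(0,1),\qquad g=2-2s .$$
Put
$$G=g\tau=H+s\mu=\frac{2\tau(H+\mu)}{2\tau+\mu}=\frac{4\ell\tau}{t(2\tau+\mu)} .$$
By (4), $h-G=-2sBa_t$ and $c_s+sBa_t^2=s\mu a_t$. Hence (10) becomes
$$s\mu\,(\tau-t)\Big(1+\frac1{t\tau}\Big)\ge\frac{\Lambda\eta}{\tau^2},\qquad \Lambda:=2\ell-\tau G-\frac{G^2}{4sB}.\tag{20}$$

To prove $\tau\ge t$, it therefore suffices to show that $\Lambda\ge0$ whenever $\tau<t$. For $\tau<t$ we have
$$\tau G<\frac{4\ell}{2d+1},\qquad \frac{G^2}{4sB}=\frac{\mu G}{4B}\cdot\frac G{s\mu}<\frac d{2d-1}\cdot\frac G{s\mu}.$$

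*Case $H\le0$.* Here $G\le s\mu$, so $\Lambda>6\ell/5-2/3>0$.

*Case $H>0$, $d\ge4$.* Since $\tau>0.23$,
$$\frac G{s\mu}=\Big(1+\frac H\mu\Big)\frac{2\tau}{2\tau-H}<6 .$$
Hence $\Lambda>6-2-24/7>0$.

*Case $H>0$, $d=2$.* Here $t<0.578$, $Ht<0.22$ and $\mu=\sqrt{12+H^2}<3.485$. We claim that $\Lambda\ge1/8$ for $0.23\le\tau\le0.75$.

Regard $H$ and $\mu$ as independent variables. For fixed $\tau$, $G$ increases and $s$ decreases in each of them. So it suffices to take $H=0.378$ and $\mu=3.485$. Then $G$ increases with $\tau$, and
$$\Lambda=2-\frac{\mu G^2}{2(H+\mu-G)}-\frac{\mu G^2}{6(G-H)}$$
is concave in $G$. Its values at $\tau=0.23$ and $\tau=0.75$ exceed $0.26$ and $0.127$, respectively. This proves the claim, and hence $\tau\ge t$.

It remains to prove (14). From $\mathbb E[1-x-y]\ge0$ we get $\tau^2\le\rho\le3$, so
$$1/t+5t-Ht\tau\ge2\sqrt5-0.22\sqrt3>4 .$$
If $\tau\le0.75$, then $s\mu<1.05$, and (20) gives
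$$Ht\eta\le8s\mu\,\tau H(1+t\tau)(\tau-t)\le4(\tau-t).$$
If $\tau\ge0.75$, then $Ht\eta\le0.22(3-0.75^2)<4(\tau-t)$. ∎

## 6. Proof of Theorem 2

Since $p>0$ for every $e$, the matrix $\bar X$ is positive definite. Let $U$ be the quadratic representation of $\bar X^{1/2}$; for associative $\mathbb K$ this is $Ub=\bar X^{1/2}b\bar X^{1/2}$. The map $U$ is self-adjoint, sends $I$ to $\bar X$, and permutes the positive multiples of points of $M$ [FK].

By the spectral theorem, $U^{-1}\bar K=-2\sum_{i=1}^3\tau_ic_i$, with orthogonal $c_i\in M$ whose sum is $I$. Put $P_i=Uc_i$, and let $e_i\in M$ be the normalization of $U^{-1}c_i$. Then
$$\bar X=\sum P_i,\qquad \bar K=-2\sum\tau_iP_i,\qquad \langle e_i,P_j\rangle=0\quad(i\ne j).$$
Orthogonal points of $M$ have zero Jordan product, so $e_i$ is an eigenpoint with $\tau=\tau_i$.

By Proposition 5, no $\tau_i$ vanishes. After reversing $\nu$ and relabelling if necessary, we may assume $\tau_1,\tau_2>0$. Proposition 5 then gives $\tau_1,\tau_2\ge t$.

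Let $o\in M$ be the normalization of $P_3$, and consider
$$C=\frac{X-tK+t^2Y}{1+t^2}=\exp_X\big(-(\arctan t)\,\nu\big)\in M .$$
We claim that its average satisfies
$$\langle\bar C,I-o\rangle\ge1 .\tag{21}$$

Put $\omega=(2d-1)t^2-1=d-2-Ht$. For every $e\in M$, (8) gives
$$\frac{2d(1+t^2)}p\Big(\langle\bar C,e\rangle-\frac12\Big)=\omega\eta+(\tau-t)\Big(\omega\tau+\frac\ell t+(3d-1)t\Big).\tag{22}$$

Suppose first that $\omega\ge0$. If $e\perp o$, then its value of $\tau$ is a convex combination of $\tau_1$ and $\tau_2$. So (22) gives $\langle\bar C,e\rangle\ge\frac12$. Since $I-o$ is a sum of two such points, (21) follows.

Otherwise $d=2$ and $H>0$. Then (14) and (22) give $\langle\bar C,e_i\rangle\ge\frac12$ for $i=1,2$. By (3), $\bar Y=2I-5\bar X-H\bar K/2$. Hence there are numbers $\phi_i$ with
$$\bar C-\tfrac12I=-\gamma I+\sum_i\phi_iP_i,\qquad \gamma=\frac{1-3t^2}{2(1+t^2)}>0 .$$
For $i=1,2$ we obtain $\phi_i\langle P_i,e_i\rangle\ge\gamma$, so $\phi_i>0$. Since $I-o-e_i$ is positive semidefinite, $\phi_i\langle P_i,I-o\rangle\ge\gamma$. Also $\langle P_3,I-o\rangle=0$. Summing proves (21).

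Since $\operatorname{tr}C=1$ and $\langle C,o\rangle\ge0$, (21) forces $\langle C,o\rangle=0$ everywhere on $\Sigma$. Take $e=o$. Then $x-tk+t^2y=0$, and $k^2\le4xy$ implies
$$x=t^2y,\qquad k=2ty .$$
Integrating (3) now gives $(1+t^2)\mathbb Ey=1$, that is, $\mathbb E[x+y]=1$. Since $x+y\le1$, we conclude that $x\equiv t^2/(1+t^2)$. Thus $\Sigma$ lies in a geodesic sphere centered at $o$. ∎

## 7. Proof of Theorem 1

Let $\mathcal I(v)$ be the least perimeter of a set of volume $v$, and let $\mathcal I_0(v)$ be the perimeter of a ball of volume $v$. If that ball has radius $R$, then $\mathcal I_0$ is a constant multiple of $\sin^{2d-1}R\cos^{d-1}R$. With $S=\sin^2R$,
$$\mathcal I_0'=\frac{2d-1-mS}{\sqrt{S(1-S)}},\qquad \mathcal I_0\mathcal I_0''=-q_0,\qquad q_0=\frac{2d-1}{\sin^2R}+\frac\ell{\cos^2R}.$$

**The slope at half volume.** For $d=2,4,8$, the volume fraction of the ball is, respectively,
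$$S^2,\qquad 5S^4-4S^5,\qquad \sum_{j=8}^{11}\binom{11}jS^j(1-S)^{11-j}.$$
At half volume we therefore have, respectively,
$$S=1/\sqrt2,\qquad 0.686<S<0.7,\qquad 0.676<S<0.68 .$$
For $d=2$ this gives $(\mathcal I_0')^2=10\sqrt2-14<1/7$. Substituting in the other two cases as well, we find
$$0<\mathcal I_0'(|M|/2)<H_d .\tag{23}$$

**Comparison.** The function $\mathcal I-\mathcal I_0$ is lower semicontinuous and nonpositive, and it vanishes at $0$. Its minimum on $[0,|M|/2]$ is therefore attained at some $v>0$. Let $v>0$ be any minimum point, let $\Omega$ be any isoperimetric region of volume $v$, and let $\Sigma$ be the regular part of its boundary. Let $H_{\rm out}$ be the mean curvature for the outward normal.

Deform $\Omega$ with normal velocity $\chi_j$. The perimeter becomes a smooth function $\mathcal A_j$ of the volume, with $\mathcal A_j\ge\mathcal I$ and equality at $v$. The variation formulas give
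$$\mathcal A_j'(v)=H_{\rm out},\qquad \mathcal A_j''(v)=\frac{\int(|\nabla\chi_j|^2-q\chi_j^2)}{(\int\chi_j)^2}\longrightarrow-\frac{\mathbb Eq}{\mathcal I(v)} .$$
Moreover, $\mathcal A_j-\mathcal I_0$ has a local minimum at $v$ relative to $[0,|M|/2]$.

*Suppose $v<|M|/2$.* Then $H_{\rm out}=\mathcal I_0'(v)>0$, and comparing second derivatives gives
$$\mathbb Eq\le q_0\,\mathcal I(v)/\mathcal I_0(v)\le q_0 .$$
Use the inward normal, so that $H<0$, $t=\cot R$ and $2m+Ha_t=q_0$. Integrate (5) with $s=-H/\mu\in(0,1)$. By (4),
$$\mathbb Eq\ge q_0+\mathbb E\big[sB(a-a_t)^2+(1+s)|z|^2\big].$$
So equality holds throughout. By Lemma 3, $A=a_t$ on $\mathcal V$ and $A=-t$ on $\mathcal D$.

The Jacobi equation now shows that the map $\exp(R\nu)$ has zero differential. Since $\Sigma$ is connected, it lies in a geodesic sphere of radius $R$. Hence, up to a null set, $\Omega$ is one of the two sides of that sphere. Its volume shows that it is the ball.

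*Suppose $v=|M|/2$.* After passing to the complement if necessary, we have $H_{\rm out}\ge0$. The one-sided minimum gives $H_{\rm out}\le\mathcal I_0'(v)$. By (23) and Theorem 2, $\Sigma$ lies in a geodesic sphere. So $\Omega$ is a ball or the complement of a ball.

In both cases $\mathcal I(v)=\mathcal I_0(v)$, so the minimum of $\mathcal I-\mathcal I_0$ is zero. Every $v\in(0,|M|/2]$ is then a minimum point, and the same argument identifies all isoperimetric regions. ∎
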